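# Convergent sequences in separable homogeneous compacta

Claude

*Autonomous unpublished manuscript*

## Introduction

A topological space is *homogeneous* if its homeomorphisms act transitively on it. Much of the work on homogeneous compact spaces asks how much of the good behaviour of compact groups survives when transitivity is all that is kept. The survey of Arhangel'skii and van Mill [1] gives a full account of the subject.

By a *compactum* we mean a compact Hausdorff space, and we call a convergent sequence *non-trivial* if it is not eventually constant. An infinite compact group is dyadic and so contains non-trivial convergent sequences. The most familiar infinite compacta without such sequences are the F-spaces, for instance $\beta\omega\setminus\omega$, and none of these is homogeneous [10]. In the 1950s W. Rudin asked whether every infinite homogeneous compactum contains a non-trivial convergent sequence (see [1], [15]). As far as we know, the published literature does not decide this even for separable spaces.

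The known positive results need either a small acting group or a strong countability assumption. Uspenskii [18] showed that a compactum on which an $\omega$-narrow topological group acts continuously and transitively is a Dugundji space, and hence dyadic. Under the Continuum Hypothesis, a homogeneous compactum is first countable if it has countable $\pi$-weight (van Douwen [4], van Mill [12]) or countable tightness (de la Vega [3]). Separability cannot force first countability, as the Cantor cube of weight $\mathfrak c$ shows.

Our main result is that, in the constructible universe, Rudin's question has a positive answer for every compactum of weight at most $\mathfrak c$, and so for every separable compactum. We prove rather more. In a homogeneous compactum of this weight, every point in the closure of a Baire set is the limit of a sequence from that set. If the space is not first countable, it contains the one-point compactification of an uncountable discrete space. Moreover, an infinite compactum without non-trivial convergent sequences cannot even be a factor of such a space. To show that some additional axiom is needed, we also give an example under Martin's Axiom. It follows that *Rudin's problem for separable compacta is independent of ZFC*, as is the problem for compacta of weight at most $\mathfrak c$. We make no claim about spaces of larger weight in the constructible universe.

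The division into a diamond half and a Martin's Axiom half follows Shelah's solution of the Whitehead problem [17]. In particular, the idea of using diamond on the stationary set where an obstruction occurs is his; Fleissner [6] argued similarly for normal Moore spaces. The study of a compactum through the openness of its projections onto smaller spaces goes back to Haydon [7] and Shchepin [16]. Van Douwen [4] distinguished points by the sets whose closures contain them, and we do the same.

## 1. Some preliminaries about fibres

In the first three sections $K$ is a non-empty compactum of weight at most $\aleph_1$, with a fixed embedding in $[0,1]^{\omega_1}$. For $\alpha\le\omega_1$ we put $q_\alpha(x)=x\restriction\alpha$ and $K_\alpha=q_\alpha[K]$. Thus $K_\alpha$ is metrizable when $\alpha$ is countable. The *$\alpha$-fibre* of $x\in K$ is
$$[x]_\alpha=\{y\in K: y\restriction\alpha=x\restriction\alpha\}.$$
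For countable $\alpha$ this is a closed $G_\delta$ set.

A subset of $K$ is *$\alpha$-saturated* if it is a union of $\alpha$-fibres. It is then $\beta$-saturated for all $\beta\ge\alpha$. A homeomorphism $h$ of $K$ *respects* $\alpha$ if it maps $[x]_\alpha$ onto $[h(x)]_\alpha$ for every $x$. The *Baire sets* are the members of the $\sigma$-algebra generated by the cozero sets, and a *club* is a closed unbounded subset of $\omega_1$.

The following facts are standard. The last is a case of Shchepin's spectral theorem [16].

**Lemma 1.1.**

1. *A $G_\delta$ set containing $x$ contains $[x]_\alpha$ for all sufficiently large $\alpha<\omega_1$.*
2. *The space $C(K)$ has cardinality $\mathfrak c$, and each of its members is constant on $\alpha$-fibres for some $\alpha<\omega_1$. Each Baire set is $\alpha$-saturated for some $\alpha<\omega_1$.*
3. *Each homeomorphism of $K$ respects all the ordinals in some club.*

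*Proof.* A basic neighbourhood restricts only finitely many coordinates, which gives (1). By the Stone–Weierstrass theorem, every continuous real function is the uniform limit of a sequence of rational polynomials in the coordinates. This gives the first part of (2). The second part follows because the sets which are $\alpha$-saturated for some countable $\alpha$ form a $\sigma$-algebra.

For (3), choose $\beta(\xi)<\omega_1$ so that the $\xi$th coordinates of both $h$ and $h^{-1}$ are constant on $\beta(\xi)$-fibres. Then $h$ respects every $\alpha$ such that $\beta(\xi)\le\alpha$ for all $\xi<\alpha$. ∎

We say that $q_\alpha$ is *open at* $x$ if it maps every neighbourhood of $x$ onto a neighbourhood of $x\restriction\alpha$ in $K_\alpha$. We call $x$ a *good point* if $q_\alpha$ is open at $x$ for all $\alpha$ in some club. The next lemma shows that a failure of openness is witnessed by a saturated set.

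**Lemma 1.2.** *If $q_\alpha$ is not open at $x$, there is an $\alpha$-saturated set $W$ such that $x\notin\overline W$ and $[x]_\alpha\cap\overline W\ne\emptyset$.*

*Proof.* Choose an open set $U\ni x$ such that $x\restriction\alpha$ lies in the closure of $D=K_\alpha\setminus q_\alpha[U]$, and put $W=q_\alpha^{-1}[D]$. Since $W$ misses $U$, we have $x\notin\overline W$. The compact set $q_\alpha[\overline W]$ contains $D$, and therefore contains $x\restriction\alpha$. ∎

## 2. Good points and homogeneity

Let $S\subseteq\omega_1$ be stationary. We use the principle $\diamondsuit(S)$ in the following standard form. For any non-empty set $E$ of cardinality at most $\aleph_1$ there are functions $\sigma_\alpha:\alpha\to E$ $(\alpha\in S)$ such that, for every $\sigma:\omega_1\to E$, the set
$$\{\alpha\in S:\sigma\restriction\alpha=\sigma_\alpha\}$$
is stationary. This principle implies $\mathfrak c=\aleph_1$. We write (D) for the assertion that $\diamondsuit(S)$ holds for every stationary $S\subseteq\omega_1$. Jensen [8] proved that (D) follows from $V=L$.

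**Theorem 2.1.** *Assume* (D). *If $K$ is a homogeneous compactum of weight at most $\aleph_1$, then every point of $K$ is good.*

Let us say that an ordinal $\alpha<\omega_1$ is *bad for* $x$ if there are an $\alpha$-saturated set $W$ and a non-empty $G_\delta$ set $G\subseteq[x]_\alpha$ such that
$$z\in\overline W\iff x\notin\overline W\qquad\text{for all }z\in G.\tag{$*$}$$
We write $B(x)$ for the set of ordinals that are bad for $x$. The reason for asking that $G$ be a $G_\delta$ set is that we can force a point into $G$, or into a homeomorphic image of it, by fixing only countably many coordinates.

The theorem is an immediate consequence of the next two propositions.

**Proposition 2.2.** *Suppose that, for some $x\in K$, the set $S=B(x)$ is stationary and $\diamondsuit(S)$ holds. Then $K$ is not homogeneous.*

*Proof.* For $\alpha\in S$ choose $W_\alpha$ and $G_\alpha$ witnessing that $\alpha$ is bad for $x$. Since $\mathfrak c=\aleph_1$, Lemma 1.1 allows us to take a diamond sequence $(\sigma_\alpha)_{\alpha\in S}$ for $E=C(K)$. Call a homeomorphism $h$ of $K$ a *candidate at* $\alpha\in S$ if it respects $\alpha$ and its $\xi$th coordinate function is $\sigma_\alpha(\xi)$ for each $\xi<\alpha$.

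If $g$ and $h$ are both candidates at $\alpha$, then $[g(z)]_\alpha=[h(z)]_\alpha$ for every $z$. So each $\alpha$-fibre has the same image under $g$ as under $h$. Hence $g[W_\alpha]=h[W_\alpha]$, and taking closures gives
$$g[\overline{W_\alpha}]=h[\overline{W_\alpha}].\tag{$**$}$$

We construct a strictly increasing continuous sequence $(\alpha_\nu)_{\nu<\omega_1}$ of countable ordinals, together with a decreasing sequence $(Y_\nu)$ in which $Y_\nu$ is an $\alpha_\nu$-fibre. Start with $\alpha_0=0$ and $Y_0=K$. At a limit stage take the supremum of the ordinals and the intersection of the fibres. This intersection is non-empty by compactness, and is thus a fibre of the required kind.

Suppose that $\alpha=\alpha_\nu$ and $Y_\nu$ have been defined. If $\alpha\in S$ and some candidate at $\alpha$ maps $x$ into $Y_\nu$, choose one such candidate and call it $h_\alpha$. It maps $[x]_\alpha$ onto $Y_\nu$, so $h_\alpha[G_\alpha]$ is a non-empty $G_\delta$ subset of $Y_\nu$. By Lemma 1.1 we can choose $\alpha_{\nu+1}>\alpha$ and an $\alpha_{\nu+1}$-fibre
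$$Y_{\nu+1}\subseteq h_\alpha[G_\alpha].$$
In all other cases put $\alpha_{\nu+1}=\alpha+1$, and let $Y_{\nu+1}$ be any $\alpha_{\nu+1}$-fibre contained in $Y_\nu$.

By compactness there is a point $y$ lying in every $Y_\nu$. Suppose that some homeomorphism $g$ takes $x$ to $y$. The ordinals $\alpha_\nu$ form a club, and $g$ respects all the ordinals in another club. Applying diamond to the sequence of coordinate functions of $g$, we find $\alpha=\alpha_\nu\in S$ at which $g$ is a candidate. Since $g(x)=y\in Y_\nu$, a candidate $h_\alpha$ was chosen at stage $\nu$, and $y=h_\alpha(z)$ for some $z\in G_\alpha$. Now $(**)$ gives
$$x\in\overline{W_\alpha}\iff y\in g[\overline{W_\alpha}]\iff y\in h_\alpha[\overline{W_\alpha}]\iff z\in\overline{W_\alpha}.$$
This contradicts $(*)$. ∎

The second proposition needs no additional axiom. Its proof uses both of the possibilities allowed by $(*)$.

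**Proposition 2.3.** *If $B(x)$ is non-stationary for every $x\in K$, then every point of $K$ is good.*

*Proof.* We first show that if $W$ is $\gamma$-saturated, with $\gamma<\omega_1$, and $z\in\overline W$, then $[z]_\beta\subseteq\overline W$ for some countable $\beta\ge\gamma$. If this fails, then for every countable $\beta\ge\gamma$ the set $[z]_\beta\setminus\overline W$ is a non-empty $G_\delta$. Together with the $\beta$-saturated set $W$, it witnesses that $\beta$ is bad for $z$. So $B(z)$ contains a final segment of $\omega_1$, contrary to hypothesis.

Now suppose that $\alpha<\omega_1$ and that $q_\alpha$ is not open at $x$. Take $W$ as in Lemma 1.2 and choose $z\in[x]_\alpha\cap\overline W$. By the first paragraph there is a countable $\beta\ge\alpha$ with $[z]_\beta\subseteq\overline W$. Since $x\notin\overline W$, the sets $W$ and $G=[z]_\beta$ witness that $\alpha\in B(x)$. Thus $q_\alpha$ is open at $x$ for every countable $\alpha$ outside the non-stationary set $B(x)$. ∎

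## 3. Convergent sequences

We can now state the main result.

**Theorem 3.1.** *Assume* (D). *Let $K$ be an infinite homogeneous compactum of weight at most $\mathfrak c$, and let $x\in K$.*

1. *There is a non-trivial sequence converging to $x$.*
2. *If $W$ is a Baire set and $x\in\overline W$, then some sequence in $W$ converges to $x$.*
3. *If $K$ is not first countable, then $K$ contains the one-point compactification of a discrete space of cardinality $\aleph_1$, with $x$ as the point at infinity.*

We say that a family $(p_i)_{i\in I}$ *converges* to a point if each neighbourhood of that point contains $p_i$ for all but finitely many $i$. In a product space this may be checked one coordinate at a time. We shall lift convergent families through the spaces $K_\alpha$, as is done for spectra of open maps in [7], but using openness at the limit point only.

**Lemma 3.2.** *Let $\alpha<\beta<\omega_1$ and let $q_\alpha$ be open at $x$. If $(p_i)$ converges to $x\restriction\alpha$ in $K_\alpha$, then the $p_i$ have extensions $p_i'\in K_\beta$ which converge to $x\restriction\beta$.*

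*Proof.* Fix a metric on $K_\beta$. The extensions of $p_i$ in $K_\beta$ form a non-empty compact set; let $p_i'$ be one that is nearest to $x\restriction\beta$. If $V$ is an open ball centred at $x\restriction\beta$, then $q_\alpha[q_\beta^{-1}[V]]$ is a neighbourhood of $x\restriction\alpha$. So all but finitely many $p_i$ have an extension in $V$, and for these we have $p_i'\in V$. ∎

Recall that $x$ is a *P-point* if every $G_\delta$ set containing it is a neighbourhood of it. Every infinite compactum has a point that is not a P-point, namely any accumulation point of a countably infinite subset.

**Proposition 3.3.** *Let $x$ be a good point of $K$.*

1. *If $W$ is $\gamma$-saturated for some $\gamma<\omega_1$ and $x\in\overline W$, then some sequence in $W$ converges to $x$.*
2. *If $x$ is not a P-point, then some sequence in $K\setminus\{x\}$ converges to $x$.*
3. *If $\{x\}$ is not a $G_\delta$ set, then some family $(p_i)_{i<\omega_1}$ in $K\setminus\{x\}$ converges to $x$.*

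*Proof.* Let $(\alpha_\nu)_{\nu<\omega_1}$ be the increasing enumeration of a club of ordinals $\alpha$ for which $q_\alpha$ is open at $x$, and put $\alpha_{\omega_1}=\omega_1$.

For (1) we may suppose that $\alpha_0\ge\gamma$. Since $K_{\alpha_0}$ is metrizable, there is a sequence $(p_n^0)$ in $q_{\alpha_0}[W]$ converging to $x\restriction\alpha_0$. For $\nu\le\omega_1$ we construct points $p_n^\nu\in K_{\alpha_\nu}$ which converge to $x\restriction\alpha_\nu$, with $p_n^\nu$ extending $p_n^\mu$ when $\mu<\nu$. Lemma 3.2 deals with successor stages. At a limit stage put $p_n^\nu=\bigcup_{\mu<\nu}p_n^\mu$. This lies in $K_{\alpha_\nu}$ by compactness, and convergence in each coordinate was secured at an earlier stage. The final sequence converges to $x$. It lies in $W$ because $W$ is $\alpha_0$-saturated.

For (2), Lemma 1.1 shows that some fibre $[x]_\gamma$, with $\gamma<\omega_1$, is not a neighbourhood of $x$. Apply (1) to $W=K\setminus[x]_\gamma$.

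For (3), no fibre $[x]_\alpha$ with $\alpha<\omega_1$ is a singleton. After passing to a smaller club we may therefore choose points
$$z_\nu\in[x]_{\alpha_\nu}\setminus[x]_{\alpha_{\nu+1}}\qquad(\nu<\omega_1).$$
We construct families $(p_i^\nu)_{i<\nu}$ converging to $x\restriction\alpha_\nu$ in $K_{\alpha_\nu}$, starting with the empty family. To pass from $\nu$ to $\nu+1$, extend the existing points by Lemma 3.2 and add the new point $p_\nu^{\nu+1}=z_\nu\restriction\alpha_{\nu+1}$. At a limit stage $\nu\le\omega_1$ take unions as before.

To check convergence at a limit stage in a coordinate $\xi<\alpha_\nu$, choose $\mu<\nu$ with $\xi<\alpha_\mu$. The values $p_i^\nu(\xi)$ with $i<\mu$ converge to $x(\xi)$, by the construction at stage $\mu$. Those with $\mu\le i<\nu$ are equal to $x(\xi)$, since $z_i\in[x]_{\alpha_i}$. Finally, each $p_i^{\omega_1}$ differs from $x$, because it extends $z_i\restriction\alpha_{i+1}$. ∎

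*Proof of Theorem 3.1.* Since (D) implies $\mathfrak c=\aleph_1$, Theorem 2.1 shows that every point of $K$ is good. Some point of $K$ is not a P-point, so by homogeneity none is. Assertion (1) now follows from Proposition 3.3(2), and assertion (2) from Lemma 1.1(2) and Proposition 3.3(1).

In a compactum a $G_\delta$ point has countable character. So if $K$ is not first countable, homogeneity shows that $\{x\}$ is not a $G_\delta$ set. Take a family $(p_i)$ as in Proposition 3.3(3). Since $K$ is Hausdorff, each point other than $x$ has a neighbourhood containing $p_i$ for only finitely many $i$. Thus $\{p_i:i<\omega_1\}$ is discrete and has cardinality $\aleph_1$. Adding $x$ to it gives a compact set. ∎

**Corollary 3.4.** *Assume* (D), *and let $K$ be an infinite homogeneous compactum. The conclusions of Theorem 3.1 hold if $K$ is separable. They also hold if $K$ satisfies the countable chain condition and has character at most $\mathfrak c$.*

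*Proof.* A regular space $Z$ satisfies $w(Z)\le 2^{d(Z)}$ and Shapirovskii's inequality $w(Z)\le\pi\chi(Z)^{c(Z)}$; see [9]. Here $w$, $d$, $\pi\chi$ and $c$ denote weight, density, $\pi$-character and cellularity. In either case $w(K)\le\mathfrak c$. ∎

Kunen [10] showed that many products with an infinite compact F-space as a factor are not homogeneous. In weight $\mathfrak c$, and under (D), the absence of convergent sequences in one factor is enough.

**Corollary 3.5.** *Assume* (D). *Let $L$ and $M$ be non-empty compacta of weight at most $\mathfrak c$, with $L$ infinite. If $L\times M$ is homogeneous, then $L$ contains a non-trivial convergent sequence.*

*Proof.* Embed $L$ and $M$ in $[0,1]^{\omega_1}$, and embed $L\times M$ by placing their $\xi$th coordinates in positions $2\xi$ and $2\xi+1$. For limit $\alpha$, the map $q_\alpha$ on $L\times M$ is the product of the corresponding maps on $L$ and $M$. If it is open at $(x,y)$, then the map on $L$ is open at $x$, as we see by considering neighbourhoods $U\times M$. By Theorem 2.1, every point of $L$ is therefore good. Apply Proposition 3.3(2) to a point of $L$ that is not a P-point. ∎

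## 4. Independence

In this section we show that the set-theoretic hypothesis cannot be removed from Theorem 3.1(1).

**Theorem 4.1.** *If ZFC is consistent, then each of the following statements is independent of ZFC:*

1. *every infinite separable homogeneous compactum contains a non-trivial convergent sequence;*
2. *every infinite homogeneous compactum of weight at most $\mathfrak c$ contains a non-trivial convergent sequence.*

Both statements follow from $V=L$, by Section 3. For the other direction we use a *Q-set*, that is, an uncountable $X\subseteq2^\omega$ all of whose subsets are relatively $F_\sigma$. Such sets exist under Martin's Axiom and the negation of the Continuum Hypothesis [11]. They play much the same part here as in Bing's normal non-metrizable Moore space [2]. The theorem will follow from the next proposition.

**Proposition 4.2.** *If there is a Q-set, then there is an infinite separable homogeneous compactum of weight at most $\mathfrak c$ without non-trivial convergent sequences.*

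Fix a Q-set $X$, and let $H$ be the compact group $\{0,1\}^X$, with addition modulo 2. For $n<\omega$ let $H_n$ be the finite subgroup consisting of those $g$ for which $g(x)$ depends only on $x\restriction n$. Define $c_n\in H$ by $c_n(x)=x(n)$, and put
$$F_n=c_n+H_n\quad(n<\omega),\qquad F_\omega=H_\omega=H.$$
The first assertion below is a form of the classical fact that every two-valued function on a Q-set is of the first Baire class.

**Lemma 4.3.**

1. *Every $g\in H$ is the limit of a sequence $(g_n)$ with $g_n\in H_n$.*
2. *There is no convergent sequence $(u_n)$ with $u_n\in F_n$ for all $n<\omega$.*
3. *Every non-empty open subset of $H$ meets $F_n$ for all sufficiently large $n$.*

*Proof.* For (1), write $g^{-1}(i)=\bigcup_k A_k^i$ for $i=0,1$, where the sets $A_k^i$ are closed in $X$ and increase with $k$. Given $x\in X$ and $n<\omega$, let $U$ be the set of points of $X$ extending $x\restriction n$. Take the least $k$ for which $U$ meets $A_k^0\cup A_k^1$, and let $g_n(x)$ be the least $i$ for which $U$ meets $A_k^i$. Then $g_n\in H_n$. If $x\in A_m^i$, then $U$ misses $A_m^{1-i}$ for large $n$, and so $g_n(x)=i$.

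For (2), suppose that $u_n=c_n+h_n$ converges to $u$, where $h_n\in H_n$. Choose $N(x)$ so that $u_n(x)=u(x)$ for $n\ge N(x)$. Since $X$ is uncountable, there are distinct $x,x'\in X$ with
$$N(x)=N(x')=N,\qquad u(x)=u(x'),\qquad x\restriction N=x'\restriction N.$$
Let $n$ be the first place at which $x$ and $x'$ differ, so that $n\ge N$. Then $h_n(x)=h_n(x')$ and $c_n(x)\ne c_n(x')$. Hence $u_n(x)\ne u_n(x')$, a contradiction.

For (3), note that finitely many distinct points of $X$ have distinct restrictions to $n$ once $n$ is large. An element of $F_n$ may then be prescribed arbitrarily at those points. ∎

Let $L$ be a non-empty zero-dimensional compactum, and let $T(L)$ be the set of all continuous maps from $L$ to the ordinal space $\omega+1$. Define
$$L^+=\{(z,u)\in L\times H^{T(L)}:u_t\in F_{t(z)}\text{ for all }t\in T(L)\}.$$
The set $\{(n,g):g\in F_n\}$ is closed in $(\omega+1)\times H$, so $L^+$ is a zero-dimensional compactum. The projection $\pi:L^+\to L$ is onto. If $w(L)\le\mathfrak c$, then $L$ has at most $\mathfrak c$ clopen sets, whence $|T(L)|\le\mathfrak c$ and $w(L^+)\le\mathfrak c$. As in Milovich's amalgams [13], the new coordinates are indexed by a family that is invariant under homeomorphisms of the base.

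**Lemma 4.4.** *Let $p,q\in L^+$, and let $h$ be a homeomorphism of $L$ with $h(\pi p)=\pi q$. There is a homeomorphism $h^+$ of $L^+$ such that $\pi h^+=h\pi$ and $h^+(p)=q$.*

*Proof.* The formula $(z,u)\mapsto(h(z),(u_{t\circ h})_t)$ defines a homeomorphism of $L^+$ lifting $h$; its inverse is obtained in the same way from $h^{-1}$. So it is enough to treat the case where $h$ is the identity, with $p=(z_0,v)$ and $q=(z_0,w)$.

For each $t$ we have $v_t+w_t\in H_{t(z_0)}$. We choose a continuous map $\gamma_t:\omega+1\to H$ such that
$$\gamma_t(n)\in H_n\quad(n\le\omega),\qquad \gamma_t(t(z_0))=v_t+w_t.$$
If $t(z_0)=\omega$, this is possible by Lemma 4.3(1). Otherwise we take $\gamma_t$ to be zero except at $t(z_0)$. The map
$$(z,u)\mapsto\bigl(z,(u_t+\gamma_t(t(z)))_t\bigr)$$
is a continuous involution of $L^+$ which takes $p$ to $q$. ∎

**Lemma 4.5.** *Suppose that $z_n\to z$ in $L$, where the $z_n$ are distinct and different from $z$. Then there is no convergent sequence $(p_n)$ in $L^+$ with $\pi p_n=z_n$ for all $n$.*

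*Proof.* Choose pairwise disjoint clopen sets $A_n\ni z_n$. Let $t$ take the value $n$ on $A_n$ and the value $\omega$ elsewhere. Then $t\in T(L)$, and the $t$th coordinate of $p_n$ lies in $F_n$. Now apply Lemma 4.3(2). ∎

*Proof of Proposition 4.2.* Put $L_0=2^\omega$ and $L_{\nu+1}=L_\nu^+$, and take inverse limits at limit ordinals $\nu\le\omega_1$. Each $L_\nu$ is a zero-dimensional compactum of weight at most $\mathfrak c$, and all the projections are onto. We shall show that $L_{\omega_1}$ is the required space.

Let $p,q\in L_{\omega_1}$. Start with a translation of $2^\omega$ taking the projection of $p$ to that of $q$. Using Lemma 4.4 at successor stages and inverse limits at limit stages, we obtain homeomorphisms of all the $L_\nu$ which commute with the projections and take the image of $p$ to that of $q$. Thus $L_{\omega_1}$ is homogeneous.

If $L_{\omega_1}$ had a non-trivial convergent sequence, we could suppose its terms to be distinct and different from the limit. These countably many points would have distinct projections in some $L_\nu$ with $\nu<\omega_1$. Their projections in $L_{\nu+1}$ would then contradict Lemma 4.5.

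It remains to prove separability. The space
$$R=2^\omega\times\prod_{\nu<\omega_1}\ \prod_{t\in T(L_\nu)}\ \prod_{n\le\omega}F_n$$
is a product of at most $\mathfrak c$ finite spaces. It is therefore separable, by the Hewitt–Marczewski–Pondiczery theorem [5, 2.3.15]. We define maps $\Psi_\nu:R\to L_\nu$, which need not be continuous. Let $\Psi_0$ be the projection onto $2^\omega$. If $\Psi_\nu(r)=z$, put
$$\Psi_{\nu+1}(r)=\bigl(z,(r_{\nu,t,t(z)})_{t\in T(L_\nu)}\bigr).$$
At limit stages use the induced map into the inverse limit. Observe that $\Psi_\nu$ does not depend on the coordinates $r_{\mu,t,n}$ with $\mu\ge\nu$.

We claim that $\Psi_\nu^{-1}[U]$ has non-empty interior whenever $U\subseteq L_\nu$ is non-empty and open. The initial and limit stages of an induction are immediate. For the successor stage, consider a non-empty basic open set
$$U=\{(z,u)\in L_{\nu+1}:z\in V,\ u_t\in O_t\text{ for }t\in E\},$$
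where $E\subseteq T(L_\nu)$ is finite. By Lemma 4.3(3), each set $N_t=\{n\le\omega:F_n\cap O_t\ne\emptyset\}$ is open in $\omega+1$. Since $U$ is non-empty, we can shrink $V$ to a non-empty open set with $t[V]\subseteq N_t$ for all $t\in E$.

Now take the members $t$ of $E$ in turn. If $t$ takes a finite value $n$ somewhere on $V$, replace $V$ by $V\cap t^{-1}(n)$. If it does not, then $t$ is constantly $\omega$ on $V$. We end with a non-empty open $V$ on which each $t\in E$ has a constant value $n_t\in N_t$.

By the inductive hypothesis, $\Psi_\nu^{-1}[V]$ contains a non-empty basic open set. By the observation above, we may assume that this set places no restriction on the coordinates $r_{\nu,t,n}$. Adding the conditions $r_{\nu,t,n_t}\in O_t$ for $t\in E$ gives a non-empty open subset of $\Psi_{\nu+1}^{-1}[U]$. This proves the claim. It follows that $\Psi_{\omega_1}$ maps a countable dense subset of $R$ onto a dense subset of $L_{\omega_1}$. ∎

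## 5. Open problems

In Proposition 2.2 we have no control over the stationary set $B(x)$, which is why we assumed diamond on every stationary set.

**Problem 5.1.** Does $\diamondsuit(\omega_1)$ alone imply that every infinite separable homogeneous compactum contains a non-trivial convergent sequence?

We pass from separability to weight $\aleph_1$ by means of the Continuum Hypothesis.

**Problem 5.2.** Is statement (1) of Theorem 4.1 consistent with $\mathfrak c>\aleph_1$?

Milovich [14] found close similarities between the neighbourhood bases of homogeneous compacta and those of dyadic compacta. Theorem 3.1(3) adds to these, and it is natural to ask how far the resemblance goes.

**Problem 5.3.** Assume $V=L$. Must a homogeneous compactum of weight $\aleph_1$ either be first countable or contain a copy of $2^{\omega_1}$?
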